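# A Kirchberg embedding theorem for uniform Roe algebras, and property A without finite decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniformly locally finite metric space has property A if and only if its uniform Roe algebra embeds into the uniform Roe algebra of the free group $\mathbb F_2$. We also construct a space with property A and without finite decomposition complexity (FDC), and we show that Thompson's group $F$ does not have FDC. Consequently, embeddings of uniform Roe algebras preserve neither finite asymptotic dimension nor FDC, which answers questions of Braga, Farah and Vignati. On the other hand, every embedding controls volume growth. Finally, we determine exactly which spaces of asymptotic dimension at most $d$ have a uniform Roe algebra containing that of $\mathbb Z^{d+1}$.

## 1. Introduction

A *space* is a nonempty metric space $X$ with $N_X(r):=\sup_x|B(x,r)|<\infty$ for all $r$. Its uniform Roe algebra $C^*_u(X)$ is the norm closure of the finite propagation operators on $\ell_2(X)$. An *embedding* is an injective $*$-homomorphism. Braga, Farah and Vignati [BFV] asked what an embedding $C_u^*(X)\to C^*_u(Y)$ says about the geometry of $X$.

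### Previous results

Isomorphisms are completely rigid: they force a coarse equivalence [BBFKVW], and even a bijective one [V].

If an embedding sends compact operators to compact operators, then $\operatorname{asdim}X\le\operatorname{asdim}Y$, and FDC passes from $Y$ to $X$ [BFV, Corollary 1.3]. Problem 8.1 of [BFV] asks whether these conclusions hold for all embeddings. Later work [Br, BFV2, Z] also imposes conditions on ranks or on the range. For example, Zhang [Z] uses expanders to build an embedding with hereditary range for which $X$ does not coarsely embed into $Y$.

For arbitrary embeddings, property A passes from $Y$ to $X$, because $C^*_u(X)$ is exact if and only if $X$ has property A (Sako [S2]). Guo, Li, Zhang and Zhu [GLZZ] recently proved that $C_u^*(X)$ has nuclear dimension at most one whenever $X$ has property A. This does not decide the embedding problem.

Guentner, Tessera and Yu introduced FDC in their work on topological rigidity [GTY1]. It implies both weak FDC and straight FDC, and each of these implies property A [GTY2, DZ]. To my knowledge, it has remained open whether property A implies any of these three properties, and whether Thompson's group $F$ has any of them; see [DZ] and [NR, §5].

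### New results

Let $\mathbb B\subset\mathbb F_2=\langle a,b\rangle$ be the binary tree of positive words, with the word metric.

**Theorem A.** *For a space $X$ the following are equivalent.*

1. *$X$ has property A.*
2. *$C_u^*(X)$ embeds into $C_u^*(\mathbb B)$.*
3. *$C_u^*(X)$ embeds into $C_u^*(\mathbb F_2)$.*

*The embedding in (3) can be chosen to be unital, to map $\ell_\infty(X)$ into $\ell_\infty(\mathbb F_2)$, and to extend to a normal $*$-homomorphism on $\mathcal B(\ell_2(X))$.*

This is a coarse analogue of Kirchberg's theorem that every separable exact C\*-algebra embeds into $\mathcal O_2$ [KP]. That theorem does not apply to these nonseparable algebras, and we do not use it. Theorem A implies, for instance, that the uniform Roe algebras of $\mathbb F_2$, $SL_3(\mathbb Z)$ and $\mathbb Z\wr\mathbb Z$ all embed into one another. Indeed, these groups have property A and contain free subsemigroups on two generators.

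**Theorem B.**

1. *There is a space with property A that has neither weak FDC nor straight FDC. In particular, property A does not imply FDC.*
2. *A group of type $FP_\infty$ that contains $\mathbb Z^n$ for every $n$ has neither weak FDC nor straight FDC. This applies to Thompson's group $F$.*

**Corollary.** *The algebra $C^*_u(\mathbb F_2)$ contains $C^*_u(\mathbb Z^n)$ for every $n$. It also contains the uniform Roe algebra of a space without FDC.*

Since $\operatorname{asdim}\mathbb F_2=1$, both parts of [BFV, Problem 8.1] have negative answers. The pair $X=\mathbb Z^2$, $Y=\mathbb F_2$ also answers Problems 8.2 and 8.4 of [BFV] negatively:

- By [BFV, Proposition 2.5] and the finite union theorem for asymptotic dimension, $X$ has no finite partition into pieces that map injectively and coarsely into $Y$.
- By [BFV, Corollary 1.3], no embedding $C^*_u(X)\to C^*_u(Y)$ can be cut down to one that preserves compact operators.

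The last theorem shows that some geometry survives, and that the tree in Theorem A is necessary.

**Theorem C.**

1. *Let $X$ be a connected graph of bounded degree and $Y$ a space, and suppose $C^*_u(X)$ embeds into $C_u^*(Y)$. For $x_0\in X$ and $y_0\in Y$ there is $C$ such that*
$$|B_X(x_0,r)|\le 4\,|B_Y(y_0,Cr+C)|\qquad\text{for all } r\ge0.$$
*In particular, $C_u^*(\mathbb Z^n)$ embeds into $C_u^*(\mathbb Z^m)$ if and only if $n\le m$.*

2. *For a space $Y$ with $\operatorname{asdim}Y\le d<\infty$, the following are equivalent:*
   - *(a) there is an injective coarse map $\mathbb B\to Y$;*
   - *(b) $C^*_u(X)$ embeds into $C^*_u(Y)$ for every space $X$ with property A;*
   - *(c) $C^*_u(\mathbb Z^{d+1})$ embeds into $C^*_u(Y)$.*

Theorem A is proved in §3, Theorem B in §§4–5, and Theorem C in §6. Sections 4 and 5 use no operator algebras.

## 2. Conventions

The matrix unit $e_{xy}$ sends $\delta_y$ to $\delta_x$, and $\chi_A$ is the projection onto $\ell_2(A)$. Every finite propagation operator is a finite sum of *weighted partial translations* $\sum_{y\in A}\lambda_ye_{t(y),y}$. Here $(\lambda_y)$ is bounded, and $t\colon A\to X$ is injective with $\sup_y d(y,t(y))<\infty$.

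A map is *coarse* if it sends pairs at bounded distance to pairs at bounded distance. An injective coarse map induces an isometry of $\ell_2$-spaces, and hence an embedding of uniform Roe algebras.

A bounded family of operators is *equi-approximable* if for each $\varepsilon>0$ there is $R$ such that every member is within $\varepsilon$ of an operator of propagation at most $R$. Adjoints, finite products and uniform limits of such families are again equi-approximable.

A space $X$ has *property A* if for all $r,\varepsilon>0$ there are $S$ and probability measures $\mu_x$ on $B(x,S)$ such that $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $d(x,y)\le r$. Taking square roots gives the same statement for nonnegative unit vectors in $\ell_2(X)$. Finite asymptotic dimension implies property A. For standard facts on asymptotic dimension, see [BD].

## 3. Proof of Theorem A

The implication (2)⇒(3) is clear. The algebra $C^*_u(\mathbb F_2)$ is exact and exactness passes to subalgebras, so (3)⇒(1) follows from Sako's theorem.

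Now assume that $X$ has property A. We deform a family of orthogonal diagonal projections on a tree, indexed by $X$, so that it varies more and more slowly over $X$. Parallel transport along the deformation then produces matrix units.

### 3.1. A tree of words

Fix $o\in X$. Let $T$ be the set of finite words in the alphabet $X$ that begin with $o$. Write $h(w)$ for the last letter of $w$.

For each $x$, list the points of $X$ in order of nondecreasing distance from $x$. Let $\nu(x,z)$ be the position of $z$ in this list, so that $\nu(x,z)\le N_X(d(x,z))$. Define $\theta\colon T\to\mathbb B$ by
$$\theta(o)=1,\qquad \theta(wz)=\theta(w)\,a^{\nu(h(w),z)}\,b .$$
A word can be decoded from its image letter by letter, so $\theta$ is injective. We use it to regard $T$ as a metric subspace of $\mathbb B$. Then
$$d(w,wz)\le N_X\big(d(h(w),z)\big)+1. \tag{3.1}$$

The formula $s_z\delta_w=\delta_{wz}$ defines isometries $s_z$ on $\ell_2(T)$ with orthogonal ranges. For finitely supported $\xi\in\ell_2(X)$ put $s(\xi)=\sum_z\xi(z)s_z$. Then $s(\xi)^*s(\xi)=\|\xi\|^2\,1$. We let a bounded function $f$ on $X$ act on $\ell_2(T)$ as multiplication by $f\circ h$.

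### 3.2. Slowly varying projections

Call $(\xi,\alpha)$ *admissible* if $\xi\in\ell_2(X)$ is a unit vector, $\alpha\colon X\to[0,\pi/2]$ has finite support, and $\alpha=\pi/2$ on $\operatorname{supp}\xi$. For such a pair put
$$V=s(\xi)\sin\alpha+\cos\alpha,\qquad p(\xi,\alpha)=1-VV^*.$$
Since $(\cos\alpha)\,s(\xi)=0$, we have $V^*V=\sin^2\alpha+\cos^2\alpha=1$. So $p(\xi,\alpha)$ is a projection. This is the scaling element trick of Blackadar and Cuntz [BC].

The definition and (3.1) give
$$\|p(\xi,\alpha)-p(\xi',\alpha')\|\le2\|\xi-\xi'\|+4\|\alpha-\alpha'\|_\infty, \tag{3.2}$$
$$\operatorname{prop}p(\xi,\alpha)\le 2N_X(\operatorname{diam}\operatorname{supp}\alpha)+2. \tag{3.3}$$

Let $T_x$ be the set of words that end in $x$ but not in $xx$. These sets are nonempty and pairwise disjoint. For the pair $(\delta_x,\frac\pi2 1_{\{x\}})$, the isometry $V$ appends $x$ to words ending in $x$ and fixes all other words. Hence $p(\delta_x,\frac\pi21_{\{x\}})=\chi_{T_x}$.

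**Lemma 3.1.** *There are projections $q_n(x)$ on $\ell_2(T)$, for $n\ge0$ and $x\in X$, such that:*

1. *$q_0(x)=\chi_{T_x}$;*
2. *$\sup_x\operatorname{prop}q_n(x)<\infty$ for each $n$;*
3. *$\|q_{n+1}(x)-q_n(x)\|\le1/2$;*
4. *for each $r$, the numbers $\varepsilon_n(r)=\sup_{d(x,y)\le r}\|q_n(x)-q_n(y)\|$ are summable in $n$.*

*Proof.* Put $\xi^0_x=\xi^1_x=\delta_x$ and $S_0=S_1=0$. For $k\ge2$, property A gives $S_k\ge S_{k-1}$ and nonnegative unit vectors $\xi_x^k$ supported in $B(x,S_k)$ with
$$\|\xi^k_x-\xi_y^k\|\le2^{-k}\quad\text{when } d(x,y)\le k.$$
Put $\alpha^0_x=\frac\pi21_{\{x\}}$, and for $k\ge1$ put
$$\alpha_x^k(z)=\frac\pi2\left(1-\frac{(d(x,z)-S_{k+1})_+}{k\,2^{k+1}}\right)_+ .$$
Then $\alpha_x^k=\pi/2$ on $B(x,S_{k+1})$, and $\|\alpha^k_x-\alpha^k_y\|_\infty\le2^{-k}$ when $d(x,y)\le k$.

For $t=k+u$ with $0\le u\le1$, let $\alpha^t_x=(1-u)\alpha_x^k+u\alpha_x^{k+1}$, and let $\xi_x^t$ be the normalization of $(1-u)\xi^k_x+u\xi_x^{k+1}$. This pair is admissible, because $\xi_x^t$ is supported in $B(x,S_{k+1})$. Put $p_t(x)=p(\xi^t_x,\alpha^t_x)$.

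By positivity, the vectors being normalized have norm at least $1/\sqrt2$. Normalization is $2\sqrt2$-Lipschitz on such vectors. So (3.2) shows that $t\mapsto p_t(x)$ is Lipschitz with constant $8+2\pi<15$. It also shows that
$$\|p_t(x)-p_t(y)\|\le10\cdot2^{-\lfloor t\rfloor}\quad\text{when }\lfloor t\rfloor\ge\max(2,d(x,y)).$$
Take $q_n(x)=p_{n/30}(x)$. Property (2) follows from (3.3). ∎

### 3.3. Parallel transport

We use the classical unitary that conjugates nearby projections [K, I.4.6]. Let $p,q$ be projections with $\|p-q\|\le1/2$, and put $z=qp+(1-q)(1-p)$. Then $zp=qz$ and $z^*z=zz^*=1-(p-q)^2$. The last operator commutes with $p$. Hence
$$u(q,p)=z\,\big(1-(p-q)^2\big)^{-1/2}=z\sum_{j\ge0}\binom{2j}{j}4^{-j}(p-q)^{2j}$$
is a unitary that conjugates $p$ to $q$. The series converges uniformly over all such pairs. Estimating it term by term gives an absolute constant $C$ with
$$\|u(q,p)-u(q',p')\|\le C\big(\|p-p'\|+\|q-q'\|\big).$$

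Define
$$u_n(x)=u(q_{n+1}(x),q_n(x)),\qquad U_n(x)=u_{n-1}(x)\cdots u_0(x),\qquad c_n(x,y)=U_n(x)^*U_n(y).$$
For fixed $n$, the family $\{c_n(x,y)\}_{x,y\in X}$ is equi-approximable, by Lemma 3.1(2) and the series. If $d(x,y)\le r$, then
$$\|c_{n+1}(x,y)-c_n(x,y)\|=\|u_n(x)-u_n(y)\|\le C\big(\varepsilon_n(r)+\varepsilon_{n+1}(r)\big).$$
So $c_n(x,y)$ converges in norm to a unitary $c(x,y)$, uniformly on $\{d(x,y)\le r\}$ for each $r$.

We have $c(x,y)c(y,z)=c(x,z)$ and $c(x,y)^*=c(y,x)$, since each $c_n$ satisfies these identities. Moreover $U_n(x)q_0(x)U_n(x)^*=q_n(x)$, so
$$\|c_n(x,y)q_0(y)c_n(x,y)^*-q_0(x)\|=\|q_n(y)-q_n(x)\|\longrightarrow0 .$$
Thus $c(x,y)$ maps $\ell_2(T_y)$ onto $\ell_2(T_x)$. The operators
$$E_{xy}=\chi_{T_x}\,c(x,y)\,\chi_{T_y}$$
therefore form a system of matrix units with $E_{xx}=\chi_{T_x}$. For each $r$, the family $\{E_{xy}:d(x,y)\le r\}$ is equi-approximable.

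Let $A=\bigcup_xT_x\subset\mathbb B$. The map $J(\delta_x\otimes\eta)=E_{xo}\eta$ is a unitary $\ell_2(X)\otimes\ell_2(T_o)\to\ell_2(A)$. Put
$$\Phi(v)=J(v\otimes1)J^*.$$
This is a normal, unital, injective $*$-homomorphism on $\mathcal B(\ell_2(X))$. It satisfies $\Phi(e_{xy})=E_{xy}$ and $\Phi(\ell_\infty(X))\subset\ell_\infty(A)$.

Let $v=\sum_y\lambda_ye_{t(y),y}$ be a weighted partial translation, and let $\varepsilon>0$. Choose operators $b_y$ of uniformly bounded propagation with $\|b_y-E_{t(y),y}\|\le\varepsilon$. The strong sum $\sum_y\lambda_y\chi_{T_{t(y)}}b_y\chi_{T_y}$ has finite propagation. Its blocks have orthogonal domains and orthogonal ranges, so it is within $\varepsilon\|v\|$ of $\Phi(v)$. Hence
$$\Phi(C^*_u(X))\subset C_u^*(A)\subset C^*_u(\mathbb B).$$
This proves (1)⇒(2).

### 3.4. Making the embedding unital

Applying the endomorphism $a\mapsto a^2$, $b\mapsto b^2$, we may assume $A\subset H=\langle a^2,b^2\rangle$. Let $\Sigma$ be the set of reduced words that end in $ab$.

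If $g\in\Sigma$ and $1\ne k\in H$, then at most one letter of $k$ cancels in $gk$. So $gk$ ends in a doubled letter or in $b^{-1}$, and $gk\notin\Sigma$. The isometric copies $gA$, for $g\in\Sigma$, are therefore disjoint. Repeating $\Phi$ on each copy gives a unital embedding into $C_u^*(\Sigma A)$.

Fix $a_0\in A$. Send $g\in\mathbb F_2$ to $g\,bab\,a_0$ if $g$ ends in $a^{-1}$, and to $g\,aab\,a_0$ otherwise. This is an injection $\mathbb F_2\to\Sigma A$ of bounded displacement. Applying the Schröder–Bernstein construction to it and to the inclusion $\Sigma A\subset\mathbb F_2$ gives a bijection of bounded displacement. This bijection identifies $C_u^*(\Sigma A)$ with $C_u^*(\mathbb F_2)$, spatially and preserving diagonals. Theorem A is proved. ∎

## 4. A homological obstruction to decomposition

### 4.1. Decompositions

A family of subsets of $X$ is *$r$-disjoint* if distinct members are at distance greater than $r$. It is *bounded* if its members have uniformly bounded diameter. Write $\mathcal P\xrightarrow{d,r}\mathcal Q$ if every $P\in\mathcal P$ is the union of $d$ subfamilies of $\mathcal Q$, each of which is $r$-disjoint. Increasing $d$ is harmless, so we always take $d\ge2$.

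The families with *weak FDC* [GTY2] form the smallest class that contains the bounded families and obeys the following rule. If there is $d$ such that for every $r$ we have $\mathcal P\xrightarrow{d,r}\mathcal Q$ for some $\mathcal Q$ in the class, then $\mathcal P$ is in the class. *FDC* is defined in the same way with $d=2$. The space $X$ has one of these properties if $\{X\}$ does.

The space $X$ has *straight FDC* [DZ] if for all $r_1<r_2<\cdots$ there is a finite chain $\{X\}\xrightarrow{2,r_1}\mathcal P_1\xrightarrow{2,r_2}\cdots\xrightarrow{2,r_k}\mathcal P_k$ with $\mathcal P_k$ bounded.

Weak FDC and straight FDC each imply the following condition.

> **(D)** For every function $R\colon\mathbb N\to(0,\infty)$ there is a finite chain $\{X\}=\mathcal P_0\xrightarrow{d_1,r_1}\cdots\xrightarrow{d_k,r_k}\mathcal P_k$ with $\mathcal P_k$ bounded and $r_i\ge R(d_1\cdots d_i)$ for all $i$.

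For straight FDC, choose increasing $r_i\ge R(2^i)$. For weak FDC, consider the families from which such a chain starts for every $R$. They include the bounded families. They also obey the rule: given $d$, take $r=R(d)$ and continue with the function $D\mapsto R(dD)$.

### 4.2. Towers

For a graph $G$, let $C_q(G)$ be the free abelian group on the tuples $(v_0,\dots,v_q)$ of pairwise equal or adjacent vertices. Use the usual boundary and augmentation. For a set $\mathcal P$, let $\Lambda(\mathcal P)$ be the oriented chain complex of the full simplex with vertex set $\mathcal P$. All chain maps below preserve augmentations. In §§4–5, $\mathbb Z^n$ is the graph in which $u$ and $v$ are adjacent when $\|u-v\|_\infty=1$.

We use the acyclic carrier theorem [M, §13]. Suppose each basis element $\sigma$ of a free augmented complex is assigned an acyclic subcomplex $A_\sigma$ of another augmented complex, with $A_\tau\subset A_\sigma$ whenever $\tau$ occurs in $\partial\sigma$. Then some chain map sends each $\sigma$ into $A_\sigma$. Any two such maps are chain homotopic, by a homotopy sending each $\sigma$ into $A_\sigma$.

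**Definition.** A space $X$ *has towers* if there are constants $c_1,c_2,\ldots>0$ with the following property. For every $n$ there are graphs $G_1,\dots,G_n$ and maps $p_j\colon V(G_j)\to X$ such that:

- **(T1)** $d(p_j(v),p_j(w))\le c_j$ for adjacent $v,w$.
- **(T2)** For $j<n$ there is a chain map $g_j\colon C_{\le j}(G_{j+1})\to C_*(G_j)$ such that $d(p_{j+1}(v),p_j(w))\le c_{j+1}$ whenever $v$ is a vertex of a tuple $\sigma$ and $w$ is a vertex occurring in $g_j(\sigma)$.
- **(T3)** $G_n$ contains $\mathbb Z^n$ as a subgraph, and $p_n\colon\mathbb Z^n\to X$ is a coarse embedding.

The graphs and maps may depend on $n$, but the constants $c_j$ may not.

**Theorem 4.1.** *A space that has towers fails* (D).

Let $G$ be a graph with a map $p\colon V(G)\to X$, and let $\mathcal P$ be a family of subsets of $X$. A *$(D,\rho)$-map* from $G$ to $\mathcal P$ is a chain map $\varphi\colon C_*(G)\to\Lambda(\mathcal P)$ such that

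- $\varphi$ vanishes in degrees $\ge D$, and
- $d(p(v),P)\le\rho$ whenever $v$ is a vertex of $\sigma$ and $P$ is a vertex occurring in $\varphi(\sigma)$.

The first lemma is the key step. It lets a decomposition made at a small scale be used at all larger scales, without increasing $D$.

**Lemma 4.2 (climbing).** *Let $D\le j<n$. If there is a $(D,\rho)$-map from $G_j$ to $\mathcal P$, then there is a $(D,\rho+c_{j+1})$-map from $G_{j+1}$ to $\mathcal P$.*

*Proof.* Given $\varphi$, use $\varphi g_j$ in degrees $\le j$ and zero in higher degrees. This is a chain map because $\varphi$ vanishes in degree $j$. The distance bound follows from (T2). ∎

**Lemma 4.3 (refining).** *Suppose $p$ sends adjacent vertices of $G$ to points at distance at most $c$. Suppose there is a $(D,\rho)$-map $\varphi$ from $G$ to $\mathcal P$, and that $\mathcal P\xrightarrow{d,r}\mathcal Q$ with $r\ge2\rho+3c$. Then there is a $(dD,\rho+2c)$-map from $G$ to $\mathcal Q$.*

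*Proof.* Let $K\subset C_*(G)\otimes\Lambda(\mathcal P)$ be spanned by the elements $\sigma\otimes\tau$ such that $\tau$ has at most $D$ vertices and $d(p(v),P)\le\rho+c$ for all $v\in\sigma$ and $P\in\tau$. This is a subcomplex. The Alexander–Whitney diagonal followed by $1\otimes\varphi$ is a chain map
$$\delta\colon C_*(G)\to K,\qquad (v_0,\dots,v_q)\mapsto\sum_{i=0}^q(v_0,\dots,v_i)\otimes\varphi(v_i,\dots,v_q).$$

For each $P\in\mathcal P$, fix $r$-disjoint subfamilies $\mathcal Q_P^1,\dots,\mathcal Q_P^d$ of $\mathcal Q$ whose union is $P$. For a basis element $\sigma\otimes\tau$ of $K$, put
$$S(\sigma,\tau)=\Big\{Q\in\bigcup_{P\in\tau}\bigcup_{i=1}^d\mathcal Q^i_P:\ d(p(v),Q)\le\rho+c\text{ for some }v\in\sigma\Big\}.$$
This set is nonempty, since distances to subsets of $X$ are attained. It can only shrink when $\sigma$ or $\tau$ is replaced by a face. Any two of its members are at distance at most $2\rho+3c\le r$. So each $\mathcal Q_P^i$ contributes at most one member, and $|S(\sigma,\tau)|\le dD$.

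The acyclic carrier theorem gives a chain map $\psi\colon K\to\Lambda(\mathcal Q)$ with $\psi(\sigma\otimes\tau)\in\Lambda(S(\sigma,\tau))$. These carriers vanish in degrees $\ge dD$. So $\psi\delta$ is a $(dD,\rho+2c)$-map. ∎

**Lemma 4.4.** *Let $p\colon\mathbb Z^n\to X$ be a coarse embedding and $\mathcal P$ a bounded family. Then there is no $(n,\rho)$-map from $\mathbb Z^n$ to $\mathcal P$, for any $\rho$.*

*Proof.* Suppose $\varphi$ is such a map. For each $P$ choose $u_P\in\mathbb Z^n$, with $d(p(u_P),P)\le\rho$ whenever this is possible. By the hypotheses on $p$ and $\mathcal P$, there is $b$ such that $|u_P-v|\le b$ whenever $v\in\sigma$ and $P$ occurs in $\varphi(\sigma)$.

Order $\mathcal P$ totally, and send each simplex $P_0<\dots<P_q$ to the affine singular simplex $[u_{P_0},\dots,u_{P_q}]$. Composing with $\varphi$ gives a chain map $f$ from $C_*(\mathbb Z^n)$ to the singular chains of $\mathbb R^n$. It vanishes in degree $n$.

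Let $f_0(v_0,\dots,v_q)=[v_0,\dots,v_q]$. Both $f(\sigma)$ and $f_0(\sigma)$ lie in the closed $b$-neighbourhood of the convex hull of $\sigma$. These convex sets form an acyclic carrier. Hence $f_0-f=\partial H+H\partial$, with $H$ carried by them.

Let $z\in C_n(\mathbb Z^n)$ be the fundamental chain of the standard lattice triangulation of $[-M,M]^n$, for an integer $M>b$. Then $f_0(z)=\partial Hz+H\partial z$, and $H\partial z$ avoids the origin. So $f_0(z)$ is zero in $H_n(\mathbb R^n,\mathbb R^n\setminus\{0\})\cong\mathbb Z$. But it is a generator. ∎

*Proof of Theorem 4.1.* Put $R(j)=9(c_1+\dots+c_j)$, and suppose that a chain as in (D) exists. Let $D_i=d_1\cdots d_i$, so that $1=D_0<D_1<\dots<D_k$. Take a tower of height $n=D_k$.

We construct by induction a $(D_i,\rho_i)$-map from $G_{D_i}$ to $\mathcal P_i$. For $i=0$, the augmentation is a $(1,0)$-map from $G_1$ to $\{X\}$. For the inductive step, climb from level $D_{i-1}$ to level $D_i$ using Lemma 4.2, and then apply Lemma 4.3.

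We must check the hypothesis on $r$ in Lemma 4.3. Climbing to level $j$ adds $c_j$ to $\rho$. At most one refinement takes place at level $j$, and it adds $2c_j$. So $\rho\le3(c_1+\dots+c_j)$ at level $j$, and $2\rho+3c_j\le R(j)$. For $j=D_i$ this is at most $r_i$, as required.

At the end we have an $(n,\rho_k)$-map from $G_n$ to the bounded family $\mathcal P_k$. Its restriction to $\mathbb Z^n$ contradicts Lemma 4.4. ∎

### 4.3. Proof of Theorem B(2)

Give the group $\Gamma$ a left-invariant word metric. Let $L_*$ be a resolution of $\mathbb Z$ by finitely generated free $\mathbb Z\Gamma$-modules. Let $B_q=\mathbb Z[\Gamma^{q+1}]$ be the standard resolution. Choose equivariant chain maps $B_*\to L_*\to B_*$, and call their composite $g$.

Since $L_{\le j}$ is finitely generated, there is $s_j$ such that $g(B_{\le j})$ lies in the span of the tuples of diameter at most $s_j$. Let $G_j$ be the graph on $\Gamma$ that joins points at distance at most $s_j$, and let $p_j$ be the identity. Enlarge $s_j$ so that a chosen subgroup $\mathbb Z^j\le\Gamma$ is a subgraph of $G_j$. Subgroup inclusions are coarse embeddings, so (T3) holds for every $n$.

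Let $g_j$ be the restriction of $g$ to $C_{\le j}(G_{j+1})$. It is equivariant, and its domain has finitely many orbits of basis elements. So (T1) and (T2) hold for suitable constants. Thus $\Gamma$ has towers, and Theorem 4.1 applies.

Thompson's group $F$ is of type $FP_\infty$ and contains $\mathbb Z^n$ for all $n$ [BG]. ∎

This result parallels Kropholler's theorem that torsion-free groups of type $FP_\infty$ in his hierarchy $\mathbf H\mathfrak F$ have finite cohomological dimension [Kr].

## 5. A space with property A and towers

We now prove Theorem B(1). Starting from $\mathbb Z^n$, we repeatedly replace a graph by one of smaller degree bound that still carries its low-dimensional chains. Put $\Delta_j=(j+1)3^{j+1}$.

### 5.1. One step

Fix $j\ge1$, and put $m=j+1$, $L=m^2$ and $N=\Delta_{j+1}^{m+1}$. Choose compact convex sets $H_1,\dots,H_N\subset\mathbb R^m$ such that:

- **(H1)** any $m$ of them have a common point;
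- **(H2)** a set of $\ell_\infty$-diameter at most $L$ meets at most $m$ of them.

To find such sets, identify $\mathbb R^m$ with the monic real polynomials of degree $m$. For $\ell=1,\dots,N$, take the hyperplane of polynomials that vanish at $\ell$. Any $m$ of these hyperplanes meet, and no $m+1$ do. Intersect them with a closed cube containing all the $m$-fold intersection points. By compactness, (H2) holds after a sufficiently large dilation.

For $u\in\mathbb Z^m$ let $Q_u=u+[-\frac12,\frac12]^m$. Let $M_j$ be the number of these cubes that meet $\bigcup_\ell H_\ell$. All these choices depend only on $j$.

Let $G$ be a connected graph of degree at most $\Delta_{j+1}$. Choose greedily a colouring $\kappa\colon V(G)\to\{1,\dots,N\}$ in which distinct vertices at distance at most $m$ have different colours. Define a graph $W_j(G)$ with vertex set
$$\{(z,u)\in V(G)\times\mathbb Z^m:\ Q_u\cap H_{\kappa(z)}\neq\emptyset\}.$$
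Distinct vertices $(z,u)$ and $(z',u')$ are adjacent if $d_G(z,z')\le1$ and $\|u-u'\|_\infty\le1$. The projection $W_j(G)\to G$ is surjective, $1$-Lipschitz and at most $M_j$-to-one.

**Lemma 5.1.**

1. *$W_j(G)$ has degree at most $\Delta_j$.*
2. *Vertices lying over equal or adjacent vertices of $G$ are at distance at most $2M_j$. In particular, $W_j(G)$ is connected.*
3. *There is a chain map $g\colon C_{\le j}(G)\to C_*(W_j(G))$ such that every vertex occurring in $g(\sigma)$ lies over a vertex of $\sigma$.*
4. *There are probability measures $\mu_v$ on the balls $B(v,mL^m)$ of $W_j(G)$ such that $\|\mu_v-\mu_{v'}\|_1\le2/m$ for adjacent $v,v'$.*

*Proof.* (1) Consider the neighbours $(z',u')$ of $(z,u)$. There are at most $3^m$ choices of $u'$. By (H2), each allows at most $m$ values of $\kappa(z')$. The colour determines $z'$ within $B(z,1)$, since $m\ge2$.

(2) and (3). Let $\sigma$ be a basis tuple of $C_{\le j}(G)$, so that $\sigma$ has at most $m$ vertices. Let $K_\sigma$ be the nerve of the finite family of compact convex sets $Q_u\cap H_{\kappa(z)}$, indexed by the vertices $(z,u)$ with $z\in\sigma$.

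The union of this family is $\bigcup_{z\in\sigma}H_{\kappa(z)}$, which is star-shaped by (H1). By the nerve theorem, $K_\sigma$ is contractible. Its simplices are cliques of $W_j(G)$, and $K_\tau\subset K_\sigma$ for every face $\tau$ of $\sigma$. So the ordered chain complexes of the $K_\sigma$ form an acyclic carrier, which gives (3).

If $\sigma$ is a vertex or an edge, then $K_\sigma$ is connected and has at most $2M_j$ vertices. This gives (2).

(4) For $t\in\mathbb Z^m$ let $I_t=t+\{0,\dots,L-1\}^m$. Let $K$ be a component of the subgraph induced on the vertices $(z,u)$ with $u\in I_t$. The projection of $K$ to $G$ is connected, and by (H2) it uses at most $m$ colours. A connected set of $m+1$ vertices has diameter at most $m$, and so uses $m+1$ colours. Hence the projection has at most $m$ vertices, and $|K|\le mL^m$.

For each $t$, mark one vertex in each such component. Given $v=(z,u)$, choose $t$ uniformly among the $L^m$ values with $u\in I_t$. Let $\mu_v$ be the distribution of the marked vertex in the component containing $v$.

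Adjacent vertices $v,v'$ share at least $(L-1)^m$ values of $t$, and for those values they lie in the same component. So
$$\|\mu_v-\mu_{v'}\|_1\le2\big(1-(1-1/L)^m\big)\le 2m/L=2/m.\qquad∎$$

### 5.2. The space

For each $n\ge1$, define graphs downwards by
$$G^n_n=\mathbb Z^n,\qquad G_j^n=W_j(G^n_{j+1})\quad(j=n-1,\dots,1).$$
This is allowed because $\mathbb Z^n$ has degree $3^n-1\le\Delta_n$, and then by Lemma 5.1(1) and (2).

Let $X_n=G_1^n$, a connected graph of degree at most $18$, and choose $o_n\in X_n$. On $X=\bigsqcup_nX_n$, use the graph metric within each $X_n$, and put
$$d(x,x')=d(x,o_n)+n+n'+d(o_{n'},x')\qquad(x\in X_n,\ x'\in X_{n'},\ n\ne n').$$
This metric is uniformly locally finite.

**$X$ has towers.** Put $c_1=1$ and $c_{j+1}=2M_jc_j$. These constants do not depend on $n$. Choose a section of each projection $G_j^n\to G^n_{j+1}$. By Lemma 5.1(2), it is $2M_j$-Lipschitz. Composing sections gives $c_j$-Lipschitz maps $p_j\colon G_j^n\to X_n$, so (T1) holds. Parts (2) and (3) of the lemma give (T2).

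Let $\pi_j\colon X_n\to G_j^n$ be the composite projection. It is $1$-Lipschitz and $\pi_jp_j=\mathrm{id}$. So $p_n$ is bi-Lipschitz, which gives (T3).

**$X$ has property A.** Given $r,\varepsilon>0$, choose $j>r$ with $2r/(j+1)\le\varepsilon$. For $n>j$ and $x\in X_n$, use the measure $(p_j)_*\mu_{\pi_j(x)}$, where $\mu$ is given by Lemma 5.1(4) for $G_j^n$. Points of $X_n$ at distance at most $r$ receive measures at distance at most $\varepsilon$.

Lemma 5.1(2) gives $d(x,p_j\pi_j(x))\le c_2+\dots+c_j$. So the measure assigned to $x$ is supported in a ball about $x$ whose radius depends only on $j$.

Each $X_n$ with $n>j$ is at distance greater than $r$ from its complement. It remains to treat $X_1\cup\dots\cup X_j$. Each $X_n$ is quasi-isometric to $\mathbb Z^n$, so this finite union has finite asymptotic dimension, and hence property A.

Thus $X$ has property A, and by Theorem 4.1 it fails (D). Theorem B is proved. ∎

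## 6. Proof of Theorem C

Let $\Phi\colon C_u^*(X)\to C^*_u(Y)$ be any embedding, and put $E_{xx'}=\Phi(e_{xx'})$. Variants of the next lemma appear in [BFV, §4] and [BBFVW]. We include a short proof that needs no extra hypotheses.

**Lemma 6.1.** *For every $r$, the family $\{E_{xx'}:d(x,x')\le r\}$ is equi-approximable.*

*Proof.* Let $\Omega=\{(x,x'):d(x,x')\le r\}$, and suppose the lemma fails. By the Hahn–Banach theorem there are $\varepsilon>0$, elements $\omega_k\in\Omega$, and norm-one functionals $f_k$ on $C_u^*(Y)$ such that $|f_k(E_{\omega_k})|\ge\varepsilon$ and $f_k$ vanishes on operators of propagation at most $k$. Then $f_k\to0$ pointwise.

The map $\iota\colon\ell_\infty(\Omega)\to C^*_u(X)$, $\lambda\mapsto\sum_\omega\lambda_\omega e_\omega$, is bounded. So the functionals $f_k\Phi\iota$ tend to zero weak\* in $\ell_\infty(\Omega)^*$. Phillips' lemma [P] says that their restrictions to $c_0(\Omega)$ then tend to zero in norm. This is a contradiction. ∎

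### 6.1. Growth

Choose $R$ such that, for adjacent $x,x'$, the operator $E_{xx'}$ is within $1/4$ of an operator of propagation at most $R$. Let $A'$ be the $R$-neighbourhood of a set $A\subset Y$, and suppose that $\lambda:=\|E_{x'x'}\chi_A\|\ge1/2$.

We have $\|E_{xx'}\chi_A\|=\lambda$ and $\|(1-\chi_{A'})E_{xx'}\chi_A\|\le1/4$. Therefore
$$\lambda=\|E_{xx}E_{xx'}\chi_A\|\le\|E_{xx}\chi_{A'}\|\,\lambda+\tfrac14,$$
and so $\|E_{xx}\chi_{A'}\|\ge1/2$.

Choose $R_0$ with $\|E_{x_0x_0}\chi_{B(y_0,R_0)}\|\ge1/2$, and let $A=B(y_0,R_0+Rr)$. By induction along paths, $\|E_{xx}\chi_A\|\ge1/2$ for all $x\in B(x_0,r)$. Since the projections $E_{xx}$ are orthogonal,
$$|A|\ge\sum_{x\in B(x_0,r)}\operatorname{Tr}(\chi_AE_{xx}\chi_A)\ge\tfrac14|B(x_0,r)|.$$
This proves part (1). ∎

### 6.2. The tree is necessary

In part (2), (a)⇒(b) follows from Theorem A, and (b)⇒(c) is clear.

Assume (c). Put $n=d+1$ and $X=\mathbb Z^n$, with the Euclidean metric. Let $B=E_{00}C^*_u(Y)E_{00}$ and $\varepsilon=1/100$. We show that $[1_B]=0$ in $K_0(B)$, and deduce that $Y$ has a nonamenable subset.

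**Step 1: supports.** For $\delta>0$ let $Y_x=\{y:\|E_{xx}\delta_y\|\ge\delta\}$ and $\chi_x=\chi_{Y_x}$. We claim that, for small $\delta$,
$$\|E_{xx}(1-\chi_x)\|\le\varepsilon\quad\text{for all }x. \tag{6.1}$$

By Lemma 6.1, there are operators $b_x$ of uniformly bounded propagation within $\varepsilon/8$ of $E_{xx}$. The space $Y$ has property A, and hence the operator norm localization property [S1]. So there is $M$, independent of $x$ and $\delta$, such that $b_x(1-\chi_x)$ attains at least half its norm on a unit vector with at most $M$ nonzero entries. It follows that $\|b_x(1-\chi_x)\|\le2(\varepsilon/8+\delta\sqrt M)$. This gives (6.1) for small $\delta$, and we fix such a $\delta$.

Give $Z=\{(x,y):y\in Y_x\}\subset\mathbb Z^n\times Y$ the sum metric. Each $y$ lies in at most $\delta^{-2}$ of the sets $Y_x$. So the projection $Z\to Y$ is coarse and uniformly finite-to-one. By [BFV, Proposition 2.5], $\operatorname{asdim}Z\le n-1$.

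**Step 2: a map to the sphere.** We construct maps $f\colon Z\to S^{n-1}$ with arbitrarily small Lipschitz constant such that $f(x,y)-x/|x|\to0$ as $|x|\to\infty$, uniformly in $y$.

Let $\eta>0$. Since $\operatorname{asdim}Z\le n-1$, there is a partition of unity $(\phi_i)$ on $Z$ with the following properties [BD]: at most $n$ of the functions are nonzero at any point, their supports have diameter at most some $S$, and $z\mapsto(\phi_i(z))_i$ is $\eta$-Lipschitz into $\ell_1$.

Let $\Delta$ be a regular simplex inscribed in $S^{n-1}$. Its inradius is $1/n$. Choose $(x_i,y_i)\in\operatorname{supp}\phi_i$ and a vertex $v_i$ of $\Delta$ with $\langle x_i,v_i\rangle\ge|x_i|/n$. The map $g_0=\sum_i\phi_iv_i$ takes values in $\partial\Delta$, so $1/n\le|g_0|\le1$. Also $\langle g_0(x,y),x\rangle\ge0$ when $|x|\ge(n+1)S$.

For sufficiently small $\lambda\in(0,\eta]$, the map $g(x,y)=g_0(x,y)+\lambda x$ therefore satisfies $|g|\ge1/(2n)$ everywhere. The map $f=g/|g|$ is $8n\eta$-Lipschitz and has the required limit.

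**Step 3: $[1_B]=0$.** Clifford multiplication gives a linear map $\gamma\colon\mathbb R^n\to M_k(\mathbb C)$ that is unitary on $S^{n-1}$. For even $n$, it represents a generator of $K^1(S^{n-1})$. For odd $n$, it is self-adjoint, and its positive spectral projection generates $K^0(S^{n-1})$ modulo constant classes.

Let $F_x\in M_k(\ell_\infty(Y))$ equal $\gamma(f(x,y))$ at $y\in Y_x$, and zero elsewhere. We claim that, for small $\eta$,
$$\|F_xE_{xx'}-E_{xx'}F_{x'}\|\le5\varepsilon\qquad\text{whenever }\|x-x'\|_\infty\le1. \tag{6.2}$$
Let $b$ be within $\varepsilon$ of $E_{xx'}$, with propagation at most a constant $R$ given by Lemma 6.1. By (6.1), the difference in (6.2) is within $4\varepsilon$ of $F_xb\chi_{x'}-\chi_xbF_{x'}$. This operator has propagation at most $R$, and its entries have norm at most $16n\eta(R+n)$. Its norm is thus at most $16n\eta(R+n)N_Y(R)$, which proves the claim.

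Put $D(x)=E_{0x}F_xE_{x0}\in M_k(B)$. By (6.1) and (6.2), both $D(x)^*D(x)$ and $D(x)D(x)^*$ are within $6\varepsilon$ of $1$. Also $\|D(x)-D(x')\|\le5\varepsilon$ when $\|x-x'\|_\infty\le1$.

Affine interpolation over the standard triangulation therefore extends $D$ to a continuous map $\mathbb R^n\to GL_k(B)$. It is self-adjoint when $n$ is odd. For large $|t|$, the value $D(t)$ is within $8\varepsilon$ of $\gamma(t/|t|)\otimes1_B$.

So $\gamma\otimes1_B$ on $S^{n-1}$ is homotopic to a constant map through invertibles, which are self-adjoint when $n$ is odd. Under Bott periodicity, its class modulo constant classes corresponds to $\pm[1_B]\in K_0(B)$. Hence $[1_B]=0$. In particular, $B$ has no tracial state.

**Step 4: the tree.** Put $A=Y_0$ and $E=E_{00}$. By (6.1), $E\chi_AE$ is invertible in $B$. The operator $w=\chi_AE(E\chi_AE)^{-1/2}$ satisfies $w^*w=E$ and $\chi_AE\chi_A\le ww^*\le\chi_A$.

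Suppose $A$ had a Følner sequence $(A_i)$. A weak\* limit point $\tau$ of the states $b\mapsto\operatorname{Tr}(\chi_{A_i}b)/|A_i|$ would be a trace on $C^*_u(A)$ with $\tau(ww^*)\ge\delta^2$. Then $b\mapsto\tau(wbw^*)/\tau(ww^*)$ would be a tracial state on $B$. So $A$ is nonamenable.

The rest is standard; compare [KMR]. For some $r$, the $r$-neighbourhood in $A$ of every finite subset of $A$ is at least twice as large as that subset. Hall's theorem gives injections $t_0,t_1\colon A\to A$ with bounded displacement and disjoint ranges. Put $t_a=t_0t_0$ and $t_b=t_0t_1$, and pick $y\in t_1(A)$. The map
$$\ell_1\cdots\ell_j\longmapsto t_{\ell_j}\cdots t_{\ell_1}(y)$$
is an injective Lipschitz map $\mathbb B\to Y$. This proves (a). ∎

## 7. Two remarks

**Hilbert space embeddability.** This property is not inherited either, even under rank-preserving embeddings. We record a short argument, since it answers [BFV, Problem 8.5(2)].

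By [AGS], there are finite connected $4$-regular graphs $Y_n$, with girth tending to infinity, whose coarse disjoint union $Y$ coarsely embeds into Hilbert space. By [MSS], each $Y_n$ has a double cover $X_n$, with deck involution $\sigma$, whose adjacency operator is at most $2\sqrt3$ on $\sigma$-odd functions. In particular, $X_n$ is connected.

If $f$ is a $1$-Lipschitz map from $X_n$ to a Hilbert space, this bound applied to $f-f\circ\sigma$ gives
$$(4-2\sqrt3)\sum_x\|f(x)-f(\sigma x)\|^2\le8|X_n|.$$
So $\|f(x)-f(\sigma x)\|\le4$ for some $x$, although $d(x,\sigma x)\ge\operatorname{girth}Y_n$. Hence the coarse disjoint union $X$ of the $X_n$ does not coarsely embed into Hilbert space. Yet $X$ admits an injective coarse map into $Y\times\{0,1\}$, which does.

**Groups.** The space in Theorem B(1) is not a group, and we do not know a group with property A that fails FDC. By Theorem B(2), Thompson's group $F$ would be one if it has property A.

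## References

[AGS] G. Arzhantseva, E. Guentner, J. Špakula, *Coarse non-amenability and coarse embeddings*, Geom. Funct. Anal. 22 (2012).

[BBFKVW] F. Baudier, B. Braga, I. Farah, A. Khukhro, A. Vignati, R. Willett, *Uniform Roe algebras of uniformly locally finite metric spaces are rigid*, Invent. Math. 230 (2022).

[BBFVW] F. Baudier, B. Braga, I. Farah, A. Vignati, R. Willett, *Embeddings of von Neumann algebras into uniform Roe algebras and quasi-local algebras*, arXiv:2212.14312.

[BC] B. Blackadar, J. Cuntz, *The structure of stable algebraically simple C\*-algebras*, Amer. J. Math. 104 (1982).

[BD] G. Bell, A. Dranishnikov, *Asymptotic dimension*, Topology Appl. 155 (2008).

[BFV] B. Braga, I. Farah, A. Vignati, *Embeddings of uniform Roe algebras*, Comm. Math. Phys. 377 (2020). Numbering follows arXiv:1904.07291.

[BFV2] B. Braga, I. Farah, A. Vignati, *Operator norm localization property for equi-approximable families of projections*, arXiv:2211.02775.

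[BG] K. Brown, R. Geoghegan, *An infinite-dimensional torsion-free $FP_\infty$ group*, Invent. Math. 77 (1984).

[Br] B. Braga, *Coarse quotients of metric spaces and embeddings of uniform Roe algebras*, arXiv:2009.06794.

[DZ] A. Dranishnikov, M. Zarichnyi, *Asymptotic dimension, decomposition complexity, and Haver's property C*, arXiv:1301.3484.

[GLZZ] L. Guo, K. Li, J. Zhang, J. Zhu, *Nuclear dimension of uniform Roe algebras*, arXiv:2611.18311.

[GTY1] E. Guentner, R. Tessera, G. Yu, *A notion of geometric complexity and its application to topological rigidity*, Invent. Math. 189 (2012).

[GTY2] E. Guentner, R. Tessera, G. Yu, *Discrete groups with finite decomposition complexity*, Groups Geom. Dyn. 7 (2013).

[K] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[KMR] J. Kellerhals, N. Monod, M. Rørdam, *Non-supramenable groups acting on locally compact spaces*, Doc. Math. 18 (2013).

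[KP] E. Kirchberg, N. C. Phillips, *Embedding of exact C\*-algebras in the Cuntz algebra $\mathcal O_2$*, J. Reine Angew. Math. 525 (2000).

[Kr] P. Kropholler, *On groups of type $(FP)_\infty$*, J. Pure Appl. Algebra 90 (1993).

[M] J. Munkres, *Elements of Algebraic Topology*, Addison-Wesley, 1984.

[MSS] A. Marcus, D. Spielman, N. Srivastava, *Interlacing families I: bipartite Ramanujan graphs of all degrees*, Ann. of Math. 182 (2015).

[NR] A. Nicas, D. Rosenthal, *Hyperbolic dimension and decomposition complexity*, arXiv:1509.06437.

[P] R. S. Phillips, *On linear transformations*, Trans. Amer. Math. Soc. 48 (1940).

[S1] H. Sako, *Property A and the operator norm localization property for discrete metric spaces*, J. Reine Angew. Math. 690 (2014).

[S2] H. Sako, *Finite-dimensional approximation properties for uniform Roe algebras*, J. London Math. Soc. 102 (2020).

[V] A. Vignati, *The rigidity problem for uniform Roe algebras*, arXiv:2602.01998.

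[Z] T. Zhang, *On the embedding rigidity problem for uniformly locally finite coarse spaces*, arXiv:2607.16949.
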